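# Restricted Space Algorithms for Decomposing Graphs with an Excluded Minor

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every graph with an excluded minor has a tree decomposition whose parts can be nearly embedded in a surface of bounded genus [RS03]. Several polynomial time algorithms find such a decomposition. We show that logarithmic space suffices:

- Suppose a graph can be drawn in a fixed surface with all crossings inside a few well separated discs of bounded depth. Then vortices covering the crossings can be found in logspace, without access to the drawing.
- For every $h$, the Robertson–Seymour decomposition of a $K_h$-minor-free graph, with all its apex sets, embeddings and vortices, can be computed in logspace, and hence in $\mathrm{NC}^2$. To our knowledge, logspace and NC algorithms were previously available only for classes that need no vortices.
- As a corollary, reachability in $K_h$-minor-free digraphs is decidable in polynomial time and $\tilde O(n^{2/3})$ space simultaneously. The algorithm of Chakraborty et al. [CPTVY14] with these bounds needs the decomposition as part of its input.

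## 1 Introduction

The structure theorem of Robertson and Seymour [RS03] describes the graphs that exclude a fixed minor. They are glued together along small separators from graphs that embed in a surface, up to boundedly many exceptional vertices (apices) and exceptional faces (vortices). Many algorithms for minor-closed classes start by computing this decomposition, which takes polynomial time [DHK05, KW11, GKR13, GSW25].

Much less is known when space is restricted. Das, Torán and Wagner [DTW10] computed tree distance decompositions of bounded width in logspace and placed isomorphism for bounded treewidth in LogCFL. Logspace algorithms are now known for tree decompositions of bounded width [EJT10], for canonization of bounded treewidth graphs [ES17], and for embeddings of bounded genus [EK14]. For excluded minors there are logspace decompositions of $K_{3,3}$-minor-free and $K_5$-minor-free graphs [DNTW09], and NC decompositions when the excluded minor has a drawing with one crossing [EV21]. None of these classes has vortices. The general algorithms modify the graph or enlarge an embedded region in long sequences of dependent steps, and we know of no NC version of them.

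In this paper we compute the full decomposition in logarithmic space, for every excluded minor (Theorem 4.4).

Two ideas that we use have counterparts in [DTW10]. First, a small separator and one further vertex name the whole subgraph behind the separator. A decomposition tree can therefore be traversed with connectivity queries and need not be stored. Second, an unknown decomposition can be recovered by guessing bounded portions of it and checking the result. A decomposition that is known to exist shows that some guess succeeds.

The obstacle is that the boundary of a vortex has unbounded length and cannot be guessed. We overcome it with systems of disjoint paths. If many disjoint paths join suitable terminals, most of them avoid all vortices, however the paths were chosen. A majority vote among the paths then certifies that a vertex lies outside a vortex. A homology argument shows that a bounded number of votes certifies every vertex outside a suitable disc around the vortex.

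Several supporting steps adapt known arguments. The outer recursion is that of [RS95], as in the logspace setting of [EJT10]. Lemma 3.4 and the path decomposition of a vortex use the ideas on transactions in [RS90, KTW20]. Crossing 3-separations are handled along the lines of [Gr16]. The simplification of the surface in Section 4.2 follows the pattern of [DKMW12].

## 2 Preliminaries

L denotes deterministic logarithmic space. Logspace functions are closed under composition and lie in $\mathrm{NC}^2$. Connected components, a spanning forest and the paths in this forest can be computed in logspace [Re08, NT95]. To *guess* a bounded number of vertices means to run through all possibilities. We check the final output, so wrong guesses do no harm.

Embeddings are given by rotation systems with edge signs. For graphs on surfaces see [MT01].

**Theorem 2.1** [EK14]. *For every $g\ge0$ there is a logspace algorithm that decides whether a graph has Euler genus at most $g$ and, if so, outputs such an embedding.*

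We write $N(K)$ for the set of neighbors of $K$ outside $K$. For $U\subseteq V(G)$, the *torso* $G\langle U\rangle$ arises from $G[U]$ by making $N(K)$ a clique for every component $K$ of $G-U$. For $Y\subseteq U$, the components of $G\langle U\rangle-Y$ are the nonempty traces on $U$ of the components of $G-Y$. A torso of a torso of $G$ is a torso of $G$.

In a tree decomposition, the intersections of adjacent bags are the *adhesion sets*, and their largest size is the *adhesion*. The torso of a bag is obtained by making its adhesion sets cliques.

An *$\alpha$-near embedding* of a graph $H$ consists of a set $A$ of at most $\alpha$ *apices* and graphs $H_0,\dots,H_m$, with $m\le\alpha$, such that:

1. $H-A$ is a subgraph of $H_0\cup\dots\cup H_m$, and $H_0$ is embedded in a surface of Euler genus at most $\alpha$.
2. The *vortices* $H_1,\dots,H_m$ are pairwise disjoint. Each meets $H_0$ exactly in the vertices of a facial cycle $u_1\dots u_n$ of $H_0$.
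3. Each vortex has a path decomposition $V_1,\dots,V_n$ with $u_j\in V_j$ and $|V_j|\le\alpha$.

A set $S$ of $2\theta+1$ vertices is *linked* if, for every $Y$ with $|Y|\le\theta$, some component of $G-Y$ contains more than $\theta$ vertices of $S$. We denote this component by $\mathrm{big}(Y)$. A linked set defines a tangle, and the grid theorem for tangles gives the following.

**Theorem 2.2** [RS91]. *For every $w$ and all sufficiently large $\theta$, a graph with a linked set of size $2\theta+1$ contains a $w$-wall such that, whenever $|Y|\le w/2$, every row that avoids $Y$ lies in $\mathrm{big}(Y)$.*

We use the local structure theorem of [RS03] in the form with a flat subwall [KTW20, Theorem 2.11]. Note that $a,g,q,d$ do not depend on $r$.

**Theorem 2.3.** *For every $h$ there are $a,g,q,d$ such that for every $r$ there is $w$ with the following property. Let $G$ be $K_h$-minor-free and let $W$ be a $w$-wall in $G$. Then there are a set $A$ of at most $a$ vertices, a drawing of $G-A$ (with crossings) in a surface of Euler genus at most $g$, and a family of closed discs such that:*

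1. *Every edge is drawn inside a disc. The boundaries of the discs meet the drawing only in vertices, called nodes, and distinct discs meet only in nodes.*
2. *All but at most $q$ discs are small, that is, they have at most three nodes. Each remaining disc, called a vortex disc, contains at most $d$ disjoint paths between any two complementary intervals of its nodes.*
3. *Some $r$-subwall of $W$ avoids $A$ and is flat: its layers are drawn concentrically in a disc free of vortex discs, and none of its cycles lies in a single small disc.*

## 3 Graphs drawn with holes

We first treat graphs without apices and without nonplanar small discs. The drawings in this section serve only for the analysis.

**Definition 3.1.** A *drawing of type $(g,q,d)$* of a graph $\Gamma$ is a drawing in a connected closed surface $\Sigma$ of Euler genus at most $g$, together with at most $q$ disjoint closed discs, the *holes*. Edges cross only inside holes. The boundary of a hole contains no vertex and crosses edges finitely often. Cutting the edges there splits the part of $\Gamma$ inside the hole into connected *pieces*.

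Every hole must have *depth* at most $d$: whenever its boundary is divided into two arcs, there is a set $Z$ of at most $d$ vertices of $\Gamma$ such that no piece of $\Gamma-Z$ in this hole meets both arcs.

**Definition 3.2.** Such a drawing is *$R$-nested* if $\Gamma$ is connected and every hole $D$ has disjoint cycles $C_1,\dots,C_R$ that avoid all holes and bound closed discs $D\subset D_1\subset\dots\subset D_R$, subject to these conditions:

- (N1) The discs of different holes are disjoint.
- (N2) Every vertex of $C_j$ starts a *ray*: a curve in $D_j$ to the boundary of $D$ that meets $\Gamma$ in one vertex of each of $C_j,\dots,C_1$ and nowhere else.
- (N3) No set of at most two vertices outside $C_1\cup C_R$ separates $C_1$ from $C_R$.

Fix a ray from $C_R$. Let $w_j$ be its vertex on $C_j$, and let $a_j$ and $b_j$ be the neighbors of $w_j$ on $C_j$ to its left and right. We call this ray a *spine* of $D$. An algorithm is given a spine by being given these $3R$ vertices.

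Throughout the section $g,q,d$ are fixed.

### 3.1 Disjoint paths in L

The following lemma may well be known. We include a proof.

**Lemma 3.3.** *For every $k$ there is a logspace algorithm that, given disjoint sets of $k$ sources and $k$ sinks in a graph, finds $k$ disjoint paths between them if such paths exist.*

*Proof.* It suffices to pass from a system $\mathcal P$ of $j<k$ paths to one of $j+1$ paths. We may assume that no inner vertex of a path is a source or a sink. A *bridge* is a component of the graph minus $V(\mathcal P)$ with its edges to $\mathcal P$, or an edge outside $\mathcal P$ with both ends on $\mathcal P$.

We keep one marker on each path, initially on its first vertex. The vertices before a marker are *open*. In each round we select the first bridge that

- contains an unused source or is attached to an open vertex, and
- contains an unused sink or is attached beyond a marker.

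If it contains an unused sink, we stop. Otherwise every marker with an attachment of the bridge beyond it moves to the last such attachment. If no bridge qualifies, the $j$ markers separate the sources from the sinks and there is no solution.

After a successful stop we trace back. If the current bridge contains an unused source, we end there. Otherwise we take an open vertex $v$ to which it is attached. By repeating the computation we find the round in which $v$ became open. We follow the path from $v$ to the marker set in that round and enter that round's bridge.

No bridge is selected twice, and the segments of $\mathcal P$ used for different rounds are edge disjoint. So we have traced, in reverse, an alternating walk as in the usual proof of Menger's theorem [Di17, Section 3.3]. Its symmetric difference with $\mathcal P$ contains $j+1$ disjoint paths as components. ∎

We have no control over the paths that this algorithm returns. The next lemma shows that most of them avoid the holes anyway.

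**Lemma 3.4.** *For every $r\ge1$ there is a constant $c(r)$ with the following property. Consider an $R$-nested drawing with $R\ge r$. Let $\delta_1,\delta_2$ be disjoint trees drawn in $\Sigma$ that avoid the discs $D_r$ of all holes. Take any family of disjoint paths of $\Gamma$, each of which starts on $\delta_1$, ends on $\delta_2$, and otherwise avoids both. Then at most $c(r)$ of the paths meet a disc $D_r$.*

*Proof.* Remove from $\Sigma$ the interiors of the discs $D_r$ and thin neighborhoods of $\delta_1$ and $\delta_2$. For every path that meets a disc $D_r$, take its initial segment up to the first contact.

These segments are disjoint arcs between different boundary components of a surface of bounded Euler characteristic. By Euler's formula (see [JMM96]), they fall into at most $c_0=c_0(g,q)$ parallel classes. In each class the two outermost arcs, together with two boundary arcs, bound a disc $\Delta$ containing the others.

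Consider a class of $m\ge3$ arcs. Its outermost arcs end in vertices $u,v$ of a cycle $C_r$. Each of the $m-2$ inner paths must leave $\Delta$ to reach $\delta_2$. It cannot cross the outermost arcs or return to $\delta_1$. Hence it has a subpath in $D_r$ that joins the two components of $C_r-\{u,v\}$.

Take rays from $u$ and $v$. If they are disjoint, their ends divide the boundary of the hole into two arcs, and we take the corresponding set $Z$ from Definition 3.1. Each inner path contains a vertex of a ray or of $Z$. Thus $m-2\le 2r+d$, and we can take $c(r)=c_0(2r+d+2)$. ∎

### 3.2 Locating a hole in L

**Lemma 3.5.** *For every $r\ge1$ there are $r^+>r$ and a logspace algorithm with the following property. Given $\Gamma$ and a spine of a hole $D$ in an $R$-nested drawing with $R>r^+$, it outputs a connected vertex set $X$ with*
$$V(\Gamma)\cap D_r\ \subseteq\ X\ \subseteq\ D_{r^+}.$$

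*Proof.* Put $m=g+2$, $\ell_0=r$, $\ell_{i+1}=\ell_i+2c(\ell_i)+1$ and $r^+=\ell_{2m}$. Let $J_i=\{\ell_i+1,\dots,\ell_{i+1}\}$ and $W=\{w_1,\dots,w_{r^+}\}$. We use two functions of a vertex $x$, a vertex set $Z$ and a stage $i\le m$.

**Blockers**$_i(x,Z)$: This lists all sets $V(P)\cup U\cup V(P')$ of the following form.

- $P$ is the path from $x$ to some vertex in the spanning forest of $\Gamma-Z$.
- $U$ is a set of $|J_{2i-1}|$ vertices.
- $P'$ is empty, or is one of the paths that Lemma 3.3 finds in $\Gamma-Z$ between $U$ and $\{w_j: j\in J_{2i-1}\}$.

**Safe**$_i(x,Z)$: This is true if $x$ and $w_1$ lie in different components of $\Gamma-Z$. For $i\ge1$ it is also true if some blocker $F$ satisfies both of the following conditions.

- Lemma 3.3 finds $|J_{2i-2}|$ disjoint paths in $\Gamma-Z-F-W$ from $\{a_j:j\in J_{2i-2}\}$ to $\{b_j:j\in J_{2i-2}\}$.
- For more than half of these paths $L$, $\mathrm{Safe}_{i-1}(x,Z_L)$ is true, where $Z_L=Z\cup V(L)\cup\{w_j:j\in J_{2i-2}\}$.

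Call $x$ *safe* if $\mathrm{Safe}_m(x,\emptyset)$ is true. The recursion has bounded depth and every blocker is determined by boundedly many vertices, so safety is decidable in logspace. We output the component of $w_1$ in the subgraph induced by the unsafe vertices.

The vertices in $D_r$ induce a connected graph, since $\Gamma$ is connected and no edge crosses $C_r$. It therefore remains to show that no vertex in $D_r$ is safe and that every vertex outside $D_{r^+}$ is safe.

Both claims use Lemma 3.4 for the paths $L$. Let $\delta_1$ consist of the edges $a_jw_j$ for $j\in J_{2i-2}$ and the part of the spine that joins them, pushed slightly to the left. Define $\delta_2$ likewise on the right. We obtain:

$(*)$ *For every blocker, fewer than half of the paths $L$ meet the disc $D_{\ell_{2i-2}}$ of some hole.*

**Vertices in $D_r$ are not safe.** Suppose that $Z$ avoids $D_r$ and $\mathrm{Safe}_i(x,Z)$ is true. If $Z$ separates $x$ from $w_1$, then $x\notin D_r$. Otherwise, by $(*)$, one of the paths $L$ in the majority avoids $D_r$. Then $Z_L$ avoids $D_r$, and $x\notin D_r$ follows by induction on $i$.

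**Vertices outside $D_{r^+}$ are safe.** Fix such a vertex $x$ and a point $o$ in $D$. Call $Z$ *good at stage $i$* if it avoids $x$ and $D_{\ell_{2i}}$, and there are $m-i$ closed curves that

- avoid all holes and $D_{\ell_{2i}}$,
- meet $\Gamma$ only in vertices of $Z$ and edges between them, and
- are linearly independent in $H_1(\Sigma\setminus\{x,o\};\mathbb Z_2)$.

The empty set is good at stage $m$. No set is good at stage $0$, because the homology group has dimension at most $g+1$. We show by induction on $i$ that $\mathrm{Safe}_i(x,Z)$ holds for every $Z$ that is good at stage $i$. We may assume that $x$ and $w_1$ are connected in $\Gamma-Z$.

We first choose a blocker. Let $P$ be the forest path from $x$ to $w_1$, stopped at its first vertex $u$ on $C_{\ell_{2i}}$. Take a ray from $u$, and let $U$ consist of its vertices on the cycles $C_j$ with $j\in J_{2i-1}$. Let $\sigma$ be the part of this ray that joins the vertices of $U$, and let $\sigma'$ be the corresponding part of the spine.

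If $\sigma$ meets $\sigma'$, let $P'$ be empty. Otherwise, arcs of the cycles $C_j$ form $|J_{2i-1}|$ disjoint paths from $\sigma$ to $\sigma'$ in $\Gamma-Z$, so Lemma 3.3 returns that many paths. By Lemma 3.4 one of them avoids $D_{\ell_{2i-1}}$, and we take it as $P'$. In both cases the blocker $F=V(P)\cup U\cup V(P')$ avoids $D_{\ell_{2i-1}}$.

Let $\gamma$ be the curve from $x$ along $P$, $\sigma$, $P'$ and the spine to $o$. It avoids the $m-i$ given curves, because $P$ and $P'$ avoid $Z$ and the rest of $\gamma$ lies in $D_{\ell_{2i}}$.

The paths $C_j-w_j$ with $j\in J_{2i-2}$ avoid $Z\cup F\cup W$. So Lemma 3.3 returns a full system of paths for the blocker $F$. By $(*)$, more than half of them avoid the discs $D_{\ell_{2i-2}}$ of all holes.

Let $L$ be one of these, say from $a_j$ to $b_{j'}$. Close it to a curve $Q$ by the edge $b_{j'}w_{j'}$, the spine from $w_{j'}$ to $w_j$, and the edge $w_ja_j$. The curve $Q$ meets $\gamma$ only in this part of the spine, which it enters from the right and leaves to the left. Its intersection number with $\gamma$ is therefore odd, so $Q$ is independent of the given curves. Hence $Z_L$ is good at stage $i-1$, and $\mathrm{Safe}_i(x,Z)$ follows. ∎

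### 3.3 Cutting out a hole

The boundary of the set $X$ may be irregular. To obtain a vortex of bounded adhesion we peel off layers of faces around $X$.

For a vertex $z$ of an embedded graph, the faces at $z$ have *level* $1$. A face without a smaller level has level $i+1$ if it shares a vertex with a face of level $i$.

**Lemma 3.6.** *Let $H$ be a connected plane multigraph, $z$ a vertex, and $f$ a face of level greater than $t$. Then there are disjoint nested cycles $C^1,\dots,C^t$ that separate $z$ from $f$. Every vertex of $C^i$ is joined to $z$ by a curve inside $C^i$ that meets $H-z$ only in one vertex of each of $C^i,\dots,C^1$. For fixed $t$ the cycles can be computed in logspace.*

*Proof.* The faces of level at most $i$ are connected in the dual graph. Let $\mathcal F_i$ be the component of $f$ among the other faces. Its complement is also connected in the dual, so the edges bounding $\mathcal F_i$ form a cycle $C^i$. The least level of a face at any vertex of $C^i$ is exactly $i$, so the cycles are disjoint.

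Every edge of $C^{i+1}$ borders a face $\varphi\in\mathcal F_i$ of level $i+1$. This face shares a vertex with a face of level $i$, and that vertex lies on $C^i$. This gives the curves. ∎

**Theorem 3.7.** *There are constants $R,d'$ and a logspace algorithm with the following property. Given $\Gamma$ and a spine for each hole of an $R$-nested drawing of type $(g,q,d)$, it writes $\Gamma$ as the union of a graph $O$ and one graph $I$ for each hole, such that:*

1. *$O$ comes with an embedding of Euler genus at most $g$.*
2. *The vertices of $I$ lie in the disc $D_R$ of its hole, and $I$ meets $O$ exactly in the vertices of a facial cycle $u_1\dots u_n$.*
3. *$I$ comes with a path decomposition $V_1,\dots,V_n$ of adhesion at most $d'$ with $u_j\in V_j$.*

*Proof.* Put $r=1^+$, $t=r+1$ and $R=(r+t)^++1$.

**Finding the cycle.** For each hole, Lemma 3.5 gives connected sets $X$ and $X'$ with
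$$V(\Gamma)\cap D_1\subseteq X\subseteq D_r\qquad\text{and}\qquad V(\Gamma)\cap D_{r+t}\subseteq X'\subseteq D_{R-1}.$$
Let $K$ be the component of $\Gamma-X'$ that contains $w_R$. It contains $C_R$ and every vertex outside $D_R$.

Contract $X$ to a vertex $z_0$ and $K$ to a vertex $z_1$, and call the result $H$. This is a minor of the plane graph between $C_1$ and $C_R$, so it inherits a plane embedding from the drawing. We do not know that embedding. Instead we compute some plane embedding $\Pi$ of $H$ by Theorem 2.1.

Whether a cycle of $H-\{z_0,z_1\}$ has $z_0$ and $z_1$ on different sides does not depend on the embedding. Indeed, (N3) gives three internally disjoint $z_0$–$z_1$ paths. In any embedding, a segment of the cycle that leads directly from one of these paths to another runs in the face between them. So the winding number of the cycle in the sphere minus $\{z_0,z_1\}$ is determined, up to sign, by the order in which it visits the three paths.

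Consequently the $t$ cycles $C_{r+1},\dots,C_{r+t}$ separate $z_0$ from $z_1$ in $\Pi$, and all faces at $z_1$ have level greater than $t$ with respect to $z_0$. Lemma 3.6 yields cycles $C^1,\dots,C^t$. Put $C=C^t$.

Let $I$ consist of the vertices of $C$ and everything on the side of $z_0$ in $\Pi$, with $X$ expanded again. Let $O$ be what remains of $\Gamma$ after removing, for every hole, the edges of $I$ and its vertices outside $C$.

**The cycle $C$ avoids $D_r$.** By the independence just shown, the cycles $C^i$ also surround the hole in the drawing. They are disjoint, hence nested. The outermost is $C$, because for $i<t$ some path from $X$ to $C^i$ avoids $C$.

If $C$ met $D_r$, some vertex of $C_r$ would lie on or outside $C$. Its ray has only $r$ vertices, but it would meet all $t>r$ cycles. This is impossible.

**The path decomposition.** Divide $C$ into two disjoint paths, and consider disjoint paths in $I$ between them. We may assume that these meet $C$ only in their ends.

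Two of the curves from Lemma 3.6 separate the two parts of $C$ in $\Pi$, so at most $2t$ of the paths avoid $X$. The remaining paths meet $D_r$. By Lemma 3.4, with the two parts of $C$ as $\delta_1$ and $\delta_2$, there are at most $c(r)$ of them. Put $d'=2t+c(r)$.

Write $C=u_1\dots u_n$. For $1\le j<n$, let $(F_j,F'_j)$ be a separation of $I$ of minimum order with $u_1,\dots,u_j\in F_j$ and $u_{j+1},\dots,u_n\in F'_j$. Subject to this, choose $F_j$ minimal and $F'_j$ maximal.

Its order is at most $d'$ by Menger's theorem, so we can find it by trying all separators. Submodularity shows that it is unique, that $F_j\subseteq F_{j+1}$, and that $F'_j\supseteq F'_{j+1}$. With $F'_0=F_n=V(I)$, the sets $V_j=F_j\cap F'_{j-1}$ form the required path decomposition.

**The embedding.** We first show that $O$ embeds in $\Sigma$ with every cycle $C$ bounding a face. For each hole, keep only the bridge of $C$ that contains $K$. What remains is drawn without crossings, outside the discs bounded by the cycles $C$.

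Any other bridge of $C$ that belongs to $O$ lies on the same side of $C$ as $z_1$ in $\Pi$. Its attachments therefore lie between two consecutive attachments of the bridge we kept. We copy these bridges from $\Pi$ into thin strips along the outside of $C$.

To compute such an embedding, attach to each $C=T_0$ copies $T_1,\dots,T_{g+1}$, joining each vertex of $T_i$ by a *rung* to its copy in $T_{i-1}$. The resulting graph still has Euler genus at most $g$, and we embed it by Theorem 2.1.

The $g+1$ copies are linearly dependent in homology modulo 2, so some nonempty set of them bounds a union of faces. Let $T_j$ be the first copy in this set. The connected graph formed by $T_0,\dots,T_{j-1}$ and their rungs avoids the set, so all rungs from $T_{j-1}$ reach $T_j$ on the same side. After the later copies are deleted, $T_j$ is facial.

Now delete the edges of $T_0,\dots,T_{j-1}$ and contract the rungs. This embeds $O$ with $C$ facial and does not increase the genus. The algorithm tries all values of $j$ for all holes. ∎

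## 4 Graphs with an excluded minor

Fix $h$, and let $a,g,q,d$ be as in Theorem 2.3. Let $b$ be a sufficiently large constant, specified in Section 4.3, and let $\theta\ge b$ be large in terms of $b$.

Suppose that $G$ is $K_h$-minor-free and $S$ is linked. Apply Theorem 2.3 to the wall from Theorem 2.2, asking for a flat subwall with at least $4b$ rows. Its outer $b$ layers $E_1,\dots,E_b$, the *rings*, have these properties:

- (E1) They are drawn concentrically around a point $p$ that lies in none of the discs of the family, in a disc free of vortex discs. Four disjoint paths in this disc each meet all rings. No ring lies in a single small disc.
- (E2) If $|Y|\le b$, every ring that avoids $Y$ lies in $\mathrm{big}(Y)$.

Property (E2) holds because each ring meets more than $b$ rows. We reduce this situation to that of Section 3.

### 4.1 Removing separations of order at most three

A ring *projects* to a torso by replacing each passage through a deleted component with the corresponding torso edge.

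**Lemma 4.1.** *From $G$, $S$ and $A$ one can compute in logspace a set $U$ with the following properties. Every component of $G-A-U$ has at most three neighbors in $U$. The graph $\Gamma^*=(G-A)\langle U\rangle$ has a drawing of type $(g,q,3d+6)$. In it, all but eight of the rings project to cycles bounding discs that contain $p$ and no hole.*

*Proof.* Put $G'=G-A$. We shrink $U$ in four rounds, starting with $V(G')$. Throughout, every component $K$ of $G'-U$ has at most three neighbors in $G'$ and differs from $\mathrm{big}(A\cup N(K))$. By (E2), every ring then meets $U$.

**The set $U$.** Let $H=G'\langle U\rangle$. A *$j$-flap* is a component of $H-Y$, with $|Y|\le j$, that is not contained in $\mathrm{big}(A\cup Y)$. A connected union of at most three $j$-flaps is again a $j$-flap if it has at most $j$ neighbors, since some ring avoids all these flaps and their neighborhoods.

Suppose that $H$ is $j$-connected and that $j$-flaps $K,K'$ intersect. Then $|N(K\cap K')|\ge j$, and submodularity gives $|N(K\cup K')|\le j$. So maximal $j$-flaps are disjoint.

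For $j\le2$ they are also nonadjacent, because two adjacent ones together have at most $2j-2\le j$ neighbors. For $j=0,1,2$ in turn we remove all maximal $j$-flaps from $U$. Each round makes the torso $(j+1)$-connected. Call the last torso $\Gamma_3$.

From now on a *flap* is a maximal 3-flap of $\Gamma_3$. Counting neighbors as above gives two facts:

- Adjacent flaps are joined by exactly one edge. We call its ends *ports*.
- If two flaps are *twins*, meaning that they have the same neighborhood, then none of their neighbors lies in a flap.

Remove from $U$ all vertices of flaps except the ports. This is the final set $U$. Every flap is a component left by deleting at most three vertices, so the four rounds run in logspace.

For a flap $K$, let $\partial K$ consist of its ports and those of its neighbors that lie in no flap. Then $|\partial K|\le3$, and $\partial K$ separates the removed part of $K$ from the rest. By 3-connectivity, $|\partial K|=3$ unless $K$ is a single port. In the former case each port of $K$ is adjacent to exactly one other flap.

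**A subgraph with planar small discs.** For one flap $K$ from each class of twins, choose a *tripod*: a subdivided claw with leaves $N(K)$ and all other vertices in $K$. Let $J\subseteq\Gamma_3$ consist of these tripods and the subgraph induced by the vertices outside the flaps.

Every edge of $\Gamma_3$ is an edge of $G'$ or can be realized through a component of $G'-V(\Gamma_3)$ whose only neighbors are its ends. So $G'$ contains a subdivision $J'$ of $J$.

We claim that the interior of a small disc contains at most one vertex of $J'$ whose degree is not two, and that such a vertex is the center of a tripod.

Let $T$ be the set of vertices of $\Gamma_3$ in this interior. Each node of the disc accounts for at most one neighbor of $T$ in $\Gamma_3$, so $|N(T)|\le3$. By (E1) and (E2), every component of $\Gamma_3[T]$ is a 3-flap, and its neighborhood is all of $N(T)$. Thus $T$ is covered by flaps.

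Suppose that two components $K_1,K_2$ lie in different flaps. If the flap containing $K_1$ were larger than $K_1$, it would contain a vertex of $N(T)$, and adding $K_2$ to it would create no new neighbor. This contradicts maximality. So $K_1$ and $K_2$ are twins, and at most one of them has a tripod. The claim follows.

Inside a small disc, $J'$ therefore consists of paths between nodes and at most one subdivided claw. We redraw this part without crossings. We then shrink each vortex disc slightly to obtain a hole. By Menger's theorem it has depth at most $d+2$, where the two extra vertices are the nodes at which the boundary is divided.

**The drawing of $\Gamma^*$.** For each tripod of a flap $K$ with $|\partial K|=3$, replace the subtree spanning $\partial K$ by a triangle on $\partial K$, drawn in a thin neighborhood of the subtree. If the center is a port, the edge opposite to it passes on the side away from its edge to the adjacent flap. No crossings arise outside the holes, and the resulting graph contains $\Gamma^*$.

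In a set witnessing the depth, replace an inner vertex of such a subtree by $\partial K$, and any other subdivision vertex by an end of its edge. This shows that the depth is at most $3d+6$.

**The rings.** Let $4<i\le b-4$, and consider an edge of the projection of $E_i$. The path along which it is drawn and the segment of $E_i$ that it replaces form a closed walk in $G'$. For some set $Y$ of at most three vertices, this walk avoids $\mathrm{big}(A\cup Y)$.

The walk therefore avoids all but three rings, and it avoids one of the four paths in (E1). Hence it stays between $E_{i-4}$ and $E_{i+4}$ and does not wind around $p$. Crossings inside small discs do not matter here, since two disjoint subgraphs cannot both pass through a disc with three nodes. So the projection of $E_i$ winds once around $p$, within the disc of (E1). ∎

We call these projections rings as well.

### 4.2 Making the drawing nested

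Put $q^*=2g+q$ and $d^*=2^{q^*}(3d+6)$. Let $R$ and $d'$ be the constants of Theorem 3.7 for type $(g,q^*,d^*)$. Put $\ell=2R+4$ and $b_0=q^*(\ell+d^*)$.

**Lemma 4.2.** *There is $Y\subseteq U$ with $|Y|\le b_0$ such that the component $\Gamma$ of $\Gamma^*-Y$ inside $\mathrm{big}(A\cup Y)$ has an $R$-nested drawing of type $(g,q^*,d^*)$. All but $b_0+R+8$ rings lie in $\Gamma$, outside the discs $D_R$.*

*Proof.* Start with $\Gamma=\Gamma^*$. A simple arc outside the holes is *short* if it avoids the drawing after at most $\ell$ vertices are deleted. We apply the following moves as long as possible. After each move we keep only the component that contains the surviving rings.

- (M1) A short arc joins two holes. Delete the vertices that obstruct it, and merge the holes along the arc. The depth at most doubles.
- (M2) A short arc has both ends on one hole and does not cut off a disc free of holes and of $p$. Delete the vertices that obstruct it, and the at most $d^*$ vertices that Definition 3.1 provides for its ends. The pieces in the hole can now be redrawn in two separate holes of no greater depth, so the arc extends to a closed curve avoiding the drawing. Cut the surface along this curve, cap the boundaries, and keep the part containing $p$.
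- (M3) After deleting at most two vertices, the component containing the surviving rings misses some hole. Delete these vertices and drop the hole.

Each move decreases twice the Euler genus plus the number of holes. In (M2), a nonseparating curve lowers the genus, while a separating curve cuts off a part with positive genus or with another hole. So there are at most $q^*$ moves, and the bounds on $|Y|$ and on the type follow.

The arcs cannot cross surviving rings. These rings therefore still bound discs that contain $p$ and no hole.

Now suppose that no move applies. Shrink each hole $D$ to a vertex $z_D$, which gives an embedded multigraph. The *ball* of $D$ is the union of the closed faces of level at most $R$ with respect to $z_D$. It avoids $p$, since more than $R$ rings survive. By (M1), the balls of different holes are disjoint and no ball contains another hole.

Join all points of the ball to $z_D$ along a breadth first tree of its faces and vertices. The fundamental group of the ball is generated by loops made of two branches of this tree and one connecting arc. Each such loop can be perturbed to a short arc. By (M2), it is contractible in the surface with $p$ and the other holes removed. Hence the ball lies in a disc that contains neither $p$ nor another hole.

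Apply Lemma 3.6 to the plane graph in the ball, with $z=z_D$ and $f$ the outer face. We obtain cycles $C_1,\dots,C_R$ satisfying (N2). Their discs contain no other hole, and the balls are disjoint, so (N1) holds.

A ray has at most $R$ vertices, so all but $R$ of the surviving rings lie outside the discs $D_R$. Finally, a set violating (N3) would allow move (M3). ∎

### 4.3 A logspace algorithm for the decomposition

Put $k=a+b_0+2d'+3$ and $b=k+b_0+R+20$. Neither constant depends on the size of the wall or on $\theta$. Algorithm 1 computes one bag of the decomposition.

---

**Algorithm 1:** Computing one bag

**Input:** A graph $G$ and a set $S$ of $2\theta+1$ vertices.
**Output:** A bag $B\supseteq S$ and a near embedding of its torso.

1. **if** some $Y$ with $|Y|\le\theta$ shows that $S$ is not linked **then** return $B=S\cup Y$, with all vertices as apices.
2. Guess $A$, and compute $\Gamma^*$ by Lemma 4.1.
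3. Guess $Y$, and let $\Gamma$ be the component of $\Gamma^*-Y$ inside $\mathrm{big}(A\cup Y)$.
4. Guess at most $q^*$ spines, and compute $O$ and the graphs $I$ by Theorem 3.7.
5. Let $B_0$ be the union of $A$, $Y$, $V(O)$ and the adhesion sets of the path decompositions. Put $B=B_0\cup S$.
6. Take $A\cup Y\cup S$ as the apices and $O$ as the embedded graph. Take as vortices the path decompositions restricted to $B_0$, with their bags made cliques.
7. **if** the output satisfies Lemma 4.3 **then** return it, **else** try the next guess.

---

**Lemma 4.3.** *There is a constant $\alpha$ such that, for $K_h$-minor-free $G$, Algorithm 1 works in logspace and returns*

- *a set $B\supseteq S$ such that every component of $G-B$ has at most $2\theta$ neighbors, and*
- *an $\alpha$-near embedding of $G\langle B\rangle$ in which all vertices of $S$ are apices.*

*Proof.* In Line 1, a component of $G-B$ has at most $\theta$ neighbors in $Y$ and at most $\theta$ further neighbors in $S$.

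Lines 2 to 4 guess boundedly many vertices and compose boundedly many logspace functions. A guess is discarded if one of these functions fails. The test in Line 7 needs only connectivity queries, a count of faces and an inspection of the bags. So any returned output is correct, and it remains to show that some guess passes the test.

Take $A$ from Theorem 2.3, and take $Y$ and the spines from Lemma 4.2. The restriction of a bag $V_j$ to $B_0$ consists of $u_j$ and the two adhesion sets of $V_j$, so it has at most $2d'+1$ vertices.

Every component of $\Gamma^*-B_0$ has its neighbors in $Y$ and at most one restricted bag. Since $G\langle B_0\rangle-A$ is a subgraph of the torso of $\Gamma^*$ on $B_0\setminus A$, Line 6 gives a near embedding of $G\langle B_0\rangle$. It also gives one of $G\langle B\rangle$, because the vertices of $S$ are apices.

Let $K$ be a component of $G-B_0$. It has at most $k$ neighbors. By Lemma 4.2, more than $k$ rings project into $O$, and one of them avoids $N(K)$. By (E2) it lies in $\mathrm{big}(N(K))$, and it contains vertices of $B_0$.

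Hence $K\ne\mathrm{big}(N(K))$, and $K$ contains at most $\theta$ vertices of $S$. Every component of $G-B$ therefore has at most $k+\theta\le2\theta$ neighbors. ∎

We now assemble the bags, naming each subproblem by a separator and a vertex as in [DTW10].

**Theorem 4.4.** *For every $h$ there are a constant $\alpha$ and a logspace algorithm that, given a $K_h$-minor-free graph, outputs a tree decomposition of adhesion at most $\alpha$ together with an $\alpha$-near embedding of the torso of every bag.*

*Proof.* The root has an empty bag, and its children are the components of $G$. Every other node is a connected set $K$ with $|N(K)|\le2\theta$. It is named by $N(K)$ and its least vertex, which takes $O(\log n)$ bits.

If $|K\cup N(K)|\le2\theta+1$, the node is a leaf with bag $K\cup N(K)$, all of whose vertices are apices. Otherwise extend $N(K)$ by the least vertices of $K$ to a set $S$ of size $2\theta+1$. Run Algorithm 1 on $G[K\cup N(K)]$ and $S$.

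The bag of $K$ is the returned set $B$. The children of $K$ are the components of $G[K]-B$. They have at most $2\theta$ neighbors, and they are proper subsets of $K$ because $S$ meets $K$.

This defines a tree decomposition whose adhesion sets are the sets $N(K)$. The adhesion set towards the parent consists of apices. Those towards the children are cliques in the torso of Lemma 4.3. So the near embeddings are as required.

To list the tree, we descend from the root towards each vertex $v$ in turn, keeping only the current node and its parent. We output a node, with its parent, bag and near embedding, when $v$ is its least vertex. Each step is a logspace function of the name of the current node, and each node is output once. ∎

The algorithm can be run on any graph. It either returns a valid decomposition or fails in Line 7 for all guesses, in which case the graph has a $K_h$ minor.

Chakraborty et al. [CPTVY14] decide reachability in $K_h$-minor-free digraphs in polynomial time and $\tilde O(n^{2/3})$ space, provided that the decomposition and its embeddings are given. Any bit of the output of Theorem 4.4 can be recomputed on demand in logarithmic space and polynomial time. We obtain:

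**Corollary 4.5.** *For every $h$, reachability in digraphs whose underlying graph is $K_h$-minor-free is decidable in polynomial time and $\tilde O(n^{2/3})$ space simultaneously.*

**Conclusions and open problems.** The decomposition of the graph minor structure theorem can be computed in logspace for every excluded minor. Space bounded and parallel algorithms may therefore assume that it is given.

We have not optimized $\alpha$, and the constant in the space bound depends on $h$. Our decomposition also depends on the order of the vertices, so it does not yield an isomorphism test. The main remaining question is whether isomorphism is in L for every proper minor-closed class. It would also be interesting to know whether the decomposition helps to place reachability in these classes in unambiguous logspace.
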